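\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{pbm}[thm]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\epsilon}
\newcommand{\tD}{\tilde D}
\newcommand{\tT}{\tilde T}
\newcommand{\pf}{\noindent{\bf Proof\,:}\quad}
\newcommand{\qed}{\hfill$\Box$\vspace{3mm}}

\begin{document}

\begin{center}
{\LARGE\bf On the isomorphism problem for group rings of locally nilpotent groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

\begin{abstract}
\noindent Every countable locally nilpotent group $G$ is shown to be determined by its integral group ring, with no restriction on its class, its rank or its torsion. If $G$ has arbitrary cardinality, any group $H$ with $\Z H\cong\Z G$ is partially isomorphic to $G$. Both results come from a rigidity theorem for group bases: after $p$-adic completion, each finitely generated subgroup of $H$ is conjugate into $G$, up to units supported on a finite normal subgroup. The main tools are a computation of determinants by means of $K_1$, and an extension of Weiss' conjugacy theorem to certain infinite groups of units.
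\end{abstract}

\noindent{\bf Keywords\,:} integral group ring, isomorphism problem, locally nilpotent group, permutation lattice, Fox quotient.\vspace{5mm}

\begin{center}{\bf Introduction}\end{center}

Let $G$ be a group and $I(G)$ the augmentation ideal of $\Z G$. Quotients of products of augmentation ideals are studied, in good part, in order to recover pieces of the group from the ring. The model is the \emph{first Fox quotient}. For an abelian normal subgroup $A$ it reads
\[ \Z G\,I(A)\big/I(G)I(A)\;\cong\;A , \]
and Whitcomb \cite{Wh} deduced from it that a finite metabelian group is determined by its integral group ring. The next Fox quotients were computed for arbitrary groups by Hartl \cite{Ha}; the third already involves torsion products and a secondary operator. For nilpotent groups of higher class the augmentation filtration offers no direct way back to the group. A group of class $c$ need not even embed into $\Z G/I^{c+1}(G)$, as Rips \cite{Ri} discovered, and this failure occurs at every prime \cite{BM}. The question behind these computations is the \emph{isomorphism problem for nilpotent groups}: if $G$ is nilpotent, does $\Z G\cong\Z H$ imply $G\cong H$?

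For finite $G$ the answer is positive, by Roggenkamp and Scott \cite{RoS}. Weiss \cite{We} proved more: for a finite $p$-group $P$, every finite group of normalized units of $\Z_pP$ is conjugate into $P$. Infinite nilpotent groups were studied by Ritter and Sehgal \cite{RiS}, by R\"ohl, who showed that $H$ is again nilpotent (see the account in \cite{Fu}), and by Furukawa \cite{Fu}. Jespers and Juriaans \cite{JJ}, addressing a problem of Sehgal, completed the case of finitely generated groups of class two, and showed that $\Z G$ determines the class of a finitely generated nilpotent group with only odd torsion. In the other direction, Mazur's construction \cite{Ma} applied to Hertweck's counterexample to the normalizer problem \cite{He} shows that finitely generated metabelian groups are \emph{not} determined by their integral group rings.

In this paper we solve the problem for all countable nilpotent groups, and more generally for all countable locally nilpotent ones.\vspace{3mm}

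\noindent{\bf Main theorem.}\quad{\it Let $G$ be a locally nilpotent group and $H$ any group with $\Z G\cong\Z H$.

{\rm (i)} If $G$ is countable then $G\cong H$.

{\rm (ii)} In general, there is a non-empty family of isomorphisms between finitely generated subgroups of $H$ and of $G$ which has the back-and-forth property.}\vspace{3mm}

\noindent This is proved in Theorem \ref{main}. Part (i) covers, for instance, all countable locally finite $p$-groups, and all countable nilpotent groups whose torsion subgroup is infinite and non-abelian. By (ii), the ring $\Z G$ always determines the finitely generated subgroups of $G$, hence its laws, and even its theory in the infinitary language $L_{\infty\omega}$. Countability can be dropped in (i) for FC-groups and for groups with finite torsion subgroup (Corollary \ref{uncount}). We do not know whether it can always be dropped (Problem \ref{open}).

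Two difficulties prevent a reduction to Weiss' theorem. First, $H$ may have infinite image in the group ring of a finite quotient of $G$. This already happens for $G=C_5\times\langle t\rangle$ and $H=C_5\times\langle ut\rangle$, where $u$ is a normalized unit of infinite order in $\Z C_5$. Second, when the torsion subgroup is infinite, the supports of the elements of $H$ need not lie in any finitely generated subgroup of $G$ whose group ring is spanned by elements of $H$. So there is no smaller instance of the problem to which one could pass.

We proceed as follows. Let $K$ be a finitely generated subgroup of $H$. Using the $K_1$ of complex group algebras we find a \emph{finite normal subgroup} $D$ of $G$ which accounts for the infinite part of the image of $K$ in all finite quotients at once (Proposition \ref{control}). Next we prove a \emph{relative rigidity theorem} (Proposition \ref{rigid}), which conjugates such infinite groups of units into the group, up to units supported on $D$. A natural retraction (Lemma \ref{rho}) then removes these units. The outcome is an embedding $\phi\colon K\to G$ such that, for every prime $p$,
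\[ v^{-1}kv\;=\;z(k)\,\phi(k)\qquad(k\in K) \]
in a $p$-adic completion of $\Z G$, where $z(k)$ is supported on $D$ and centralizes the torsion subgroup. For large $K$ these \emph{straightening maps} are unique up to conjugation in $G$, and their inverses are of the same kind. This allows us to assemble them into an isomorphism.\vspace{4mm}

\noindent{\bf Conventions.}\quad The augmentation is denoted by $\eps$, the group of units of augmentation $1$ in a group ring $RX$ by $V(RX)$, and the coefficient of the identity by $\tau$. For a finite group $D$ we write $\Sigma D$ for the sum of its elements. A \emph{finite representation} is a complex representation with finite image. If $X$ is locally nilpotent, $T(X)$ is its torsion subgroup, and the subscripts $p$, $p'$ denote primary parts of torsion groups.

When a prime $p$ is given, $W$ is the ring of Witt vectors of $\Fbar$, and $\hat L$ is the pro-$p$ completion of a finitely generated nilpotent group $L$. We use the following standard facts (see \cite{Se}). All subgroups of $L$ are closed in the profinite topology. The kernel of $L\to\hat L$ is $T(L)_{p'}$. The torsion subgroup of $\hat L$ is $T(L)_p$, and the quotient by it is the completion of $L/T(L)$. Finally, $\hat L\to\hat L_1$ is injective if $L\le L_1$.

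\tableofcontents

\section{Group bases of locally nilpotent groups}

Throughout, $G$ is locally nilpotent and $\Z H\cong\Z G$. Replacing each $h\in H$ by $\eps(h)h$, we regard $H$ as a subgroup of $V(\Z G)$ which is a basis of $\Z G$. Put $T=T(G)$ and $Q=G/T$, and let $\pi\colon\Z G\to\Z Q$ be the projection. Each finitely generated subgroup $K$ of $H$ lies in $\Z L$ for some finitely generated $L\le G$, and conversely.

\begin{lem}\label{locnil}
The group $H$ is locally nilpotent, $\pi(H)=Q$, and the kernel of $\pi|_H$ is $\tT:=T(H)$.
\end{lem}

\pf Finitely generated subgroups of $Q$ are orderable, so $V(\Z Q)=Q$. As $\pi(H)$ spans $\Z Q$, it equals $Q$. Let $K\le H$ and $L\le G$ be finitely generated with $K\subset\Z L$, and let $S$ be the kernel of $\pi|_K$. Left multiplication by $S$ fixes the non-zero element $\Sigma T(L)$ of $\Z H$, and so permutes its support in $H$ freely. Thus $S$ is finite.

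Since $K/S$ is nilpotent, the lower central series of $K$ becomes stationary at a subgroup $S_0$ of $S$. If $P$ is a finite $p$-quotient of $L$ then $V(\Z_pP)$ is a pro-$p$ group, so $S_0$ has trivial image in $\Z P$. Suppose that $u\in S_0$ has prime order $p$, and choose a finite quotient $\bar L$ of $L$ with $u\ne1$ in $\Z\bar L$. If $N$ is the Sylow $q$-subgroup of $\bar L$, with $q\neq p$, the kernel of $V(\Z\bar L)\to V(\Z[\bar L/N])$ lies in the pro-$q$ group $1+I(N)\Z_q\bar L$. Hence $u$ survives modulo $N$. Removing the primes $q\ne p$ one by one we reach a contradiction. So $S_0=1$ and $K$ is nilpotent. The kernel of $\pi|_H$ is periodic and $Q$ is torsion-free, whence the last assertion.\qed

The following correspondence is classical; we include its short proof.

\begin{lem}\label{corr}
There is an inclusion-preserving bijection $D\mapsto\tD$ between the finite normal subgroups of $G$ and those of $H$, characterized by $\Sigma D=\Sigma\tD$.
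\end{lem}

\pf Write $\Sigma D=\sum_{h\in H}n_hh$. As $\Sigma D/|D|$ is a central idempotent, its support in $H$ generates a finite group \cite[Theorem 4.3.8]{Pa}. If $h\ne1$ has finite order, the coefficient of $1$ in its expansion in the basis $G$ is zero. This is the Berman--Higman theorem, applied in a finite quotient of $\langle{\rm supp}\,h\rangle$ in which the elements of $\{1\}\cup{\rm supp}\,h$ remain distinct. Hence $n_1=1$. A central idempotent of the rational group algebra of a finite group is invariant under $h\mapsto h^{-1}$. Comparing coefficients of $1$ in $(\Sigma D)^2=|D|\,\Sigma D$ therefore gives $\sum n_h^2=|D|=\sum n_h$. So all $n_h$ are $0$ or $1$. The same equation shows that the support $\tD$ is a subgroup, and it is normal since $\Sigma D$ is central. The rest follows by symmetry, and from the fact that $D\le D^*$ if and only if $\Sigma D\,\Sigma D^*=|D|\,\Sigma D^*$.\qed

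From now on the situation is symmetric. Every statement has a \emph{mirror image}, in which $G,T,D$ are interchanged with $H,\tT,\tD$. Unless stated otherwise, $K$ denotes a finitely generated subgroup of $H$, $L$ a finitely generated subgroup of $G$, and $D$ a finite normal subgroup of $G$.

\section{The image of a group basis in finite quotients}

We say that $D$ \emph{controls} $K$ if the following holds. For every $L$ with $D\le L$ and $K\subset\Z L$, and every finite quotient $P$ of $L$ of prime power order, some subgroup of finite index in $K$ is mapped to central elements of $\Z P$ which lie in $\Z\bar D$. Here $\bar D$ is the image of $D$ in $P$.

\begin{rem}\label{large}\rm
For each prime $p$ it suffices to check this for all sufficiently large $L$. Indeed, for $L\le L_1$, every finite $p$-quotient of $L$ factors through the image of $L$ in some finite $p$-quotient of $L_1$. Consequently, if $D$ controls $K$ then so does any larger $D^*$, and $D$ controls every subgroup of $H$ containing $K$ with finite index. Finite subgroups of $H$ are controlled by the trivial group.
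\end{rem}

We shall see that every $K$ is controlled by some $D$. The first ingredient concerns arbitrary units.

\begin{lem}\label{K1}
Let $L$ be a finitely generated nilpotent group, $u$ a unit of $\C L$, and $f\colon\C^\times\to\Q$ a homomorphism. There is an element $\lambda\in\C T(L)$, central in $\C L$, such that
\[ f(\det\sigma(u))={\rm tr}\,\sigma(\lambda)\quad\mbox{for all finite representations $\sigma$ of $L$.} \]
\end{lem}

\pf Each $\sigma$ defines a homomorphism $d_\sigma=f\circ\det\circ\,\sigma$ on $K_1(\C L)$. Let $X$ be the subgroup of those $x\in K_1(\C L)$ for which there is $\lambda\in\C T(L)$ with $d_\sigma(x)={\rm tr}\,\sigma(\lambda)$ for all $\sigma$. Note that $mx\in X$ with $m\geq1$ implies $x\in X$. We show by induction on the Hirsch length that $X=K_1(\C L)$ and that $K_0(\C T(L))\to K_0(\C L)$ is onto. Averaging $\lambda$ over its finitely many conjugates under $L$ then proves the lemma.

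If $L$ is finite, take $\lambda=\sum_\chi\chi(1)^{-1}d_\chi(x)e_\chi$, where the $e_\chi$ are the primitive central idempotents. Otherwise $L=L_0\rtimes\langle t\rangle$ with $t$ of infinite order and $T(L_0)=T(L)$. The ring $R=\C L_0$ is noetherian of finite global dimension. So by Farrell and Hsiang \cite{FH} there is an exact sequence
\[ K_1(R)\to K_1(\C L)\stackrel{\partial}{\longrightarrow}K_0(R)\stackrel{1-t}{\longrightarrow}K_0(R)\to K_0(\C L)\to0 , \]
in which $t$ acts by conjugation. If $w$ lies in the skew polynomial ring $R[t]$ and is invertible in $\C L$, then $\partial[w]$ is, up to a fixed sign, the class of the $R$-module $R[t]/wR[t]$. The assertion on $K_0$ follows by induction, and so does the fact that the image of $K_1(R)$ lies in $X$.

Choose $m\ge1$ such that $t^m$ centralizes $T(L)$. For an idempotent $e\in\C T(L)$ put $w_e=t^me+1-e$. This is a unit, and the eigenvalues of $\sigma(w_e)$ are roots of unity, so $[w_e]\in X$. Moreover
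\[ R[t]/w_eR[t]\cong\bigoplus_{i=0}^{m-1}et^iR,\qquad\mbox{whence}\qquad\partial[w_e]=\pm\sum_{i=0}^{m-1}[t^{-i}et^iR] . \]
Now let $x\in K_1(\C L)$. By induction $\partial x=\sum_jn_j[e_jR]$ with idempotents $e_j\in\C T(L)$. As $\partial x$ is invariant under $t$, we get $m\,\partial x=\pm\sum_jn_j\partial[w_{e_j}]$. By exactness $mx\in X$, and so $x\in X$.\qed

The second ingredient uses that $H$ is a basis.

\begin{lem}\label{scalar}
Let $K\subset\Z L$ and let $\sigma$ be an irreducible finite representation of $L$. Then a subgroup of finite index in $K$ acts on $\sigma$ by scalars.
\end{lem}

\pf Choose finitely generated groups $K\le K_1\le H$ and $L\le L_1\le G$ with $\Z L\subset\Z K_1\subset\Z L_1$. Since $\ker\sigma$ is closed in $L_1$, some finite representation of $L_1$ contains $\sigma$ on restriction to $L$. Among its composition factors as a $\C K_1$-module there is one, say $\sigma_1$, which has $\sigma$ as a composition factor over $\C L$.

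The group $Y=\sigma_1(K_1)$ is finitely generated, nilpotent and irreducible. The central elements of $[Y,Y]$ are scalars of determinant $1$, hence finite in number. A normal subgroup of a finitely generated nilpotent group which has finite intersection with the centre is finite. So $[Y,Y]$ is finite, and the centre of $Y$ has finite index. Thus a subgroup of finite index in $K$ acts by scalars on $\sigma_1$. As $K\subset\C L$, it does so on $\sigma$.\qed

\begin{prop}\label{control}
If $K\subset\Z L$, then $K$ is controlled by the largest normal subgroup $D$ of $G$ contained in $T(L)$.
\end{prop}

\pf Let $k\in K$, let $f\colon\C^\times\to\Q$ be a homomorphism, and let $\lambda\in\C T(L)$ be given by Lemma \ref{K1} for $u=k$. Consider any $L_1\ge L$ and any irreducible finite representation $\sigma$ of $L_1$. By Lemma \ref{scalar} a power of $\sigma(k)$ is scalar, so $f$ takes one and the same value $f_\sigma(k)$ on all eigenvalues of $\sigma(k)$. On each irreducible constituent of $\sigma|_L$ the element $\lambda$ acts by a scalar, and by Lemma \ref{K1} this scalar is $f_\sigma(k)$. Hence
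\begin{equation}\label{lambda}
\sigma(\lambda)=f_\sigma(k)\cdot{\rm id}.
\end{equation}
As $L_1$ is residually finite and arbitrary, $\lambda$ is central in $\C G$. Its support is therefore a normal subset of $G$ inside $T(L)$, so that $\lambda\in\C D$.

Now let $P$ be a finite quotient of $L_1$. By Lemma \ref{scalar} a subgroup $N$ of finite index in $K$ is mapped into the centre of $\Z P$. Let $k\in N$ act on the irreducible representation $\sigma$ of $P$ by the scalar $\omega_\sigma$. If $\sigma$ and $\sigma'$ have a common constituent on $\bar D$, then (\ref{lambda}) gives $f(\omega_\sigma)=f(\omega_{\sigma'})$. This holds for every $f$, so $\omega_\sigma/\omega_{\sigma'}$ is a root of unity. Thus for some $m\geq 1$ the scalar $\omega_\sigma^m$ depends only on the $P$-orbit of irreducible characters of $\bar D$ lying under $\sigma$. By Clifford's theorem this means that the image of $k^m$ lies in $\C\bar D$, hence in $\Z\bar D$. The image of $N$ is a finitely generated abelian group, so a subgroup of finite index in $N$ is mapped into $\Z\bar D$. Remark \ref{large} completes the proof.\qed

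\section{A relative rigidity theorem}

Fix a prime $p$. We use the two main results of \cite{We}; see also \cite{MSZ}.

\begin{thm}[Weiss]\label{weiss}
{\rm (a)} Let $\Omega$ be a finite $p$-group, $N$ a normal subgroup and $E$ a $\Z_p\Omega$-lattice. If $E$ is free over $\Z_pN$ and $E^N$ is a permutation lattice, then $E$ is a permutation lattice.

{\rm (b)} If $P$ is a finite $p$-group, every finite subgroup of $V(\Z_pP)$ is conjugate in $V(\Z_pP)$ to a subgroup of $P$.
\end{thm}

\noindent In (a) the invariants $E^N$ can be replaced by the coinvariants, to which they are isomorphic by the norm map.

For a finitely generated pro-$p$ group $P$, possibly finite, let $W[[P]]$ be the inverse limit of the rings $(W/p^n)[P/U]$, with $U$ open and normal. It is a local ring, and its units are the elements whose augmentation is a unit. For a finite normal subgroup $D$ of $P$ we consider the group of units
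\[ \Gamma(P,D)=V(WD)\cdot P . \]
It maps onto $P/D$. If $U$ is open and normal with $U\cap D=1$, then $\Gamma(P,D)/U=\Gamma(P/U,D)$, and $\Gamma(P,D)$ is the inverse limit of these groups. The next lemma is a variant of Coleman's argument \cite{Co}.

\begin{lem}\label{coleman}
Let $\alpha,\beta$ be homomorphisms from a group $X$ to $\Gamma(P,D)$, and let $w$ be a unit of $W[[P]]$ with $\alpha(x)w=w\beta(x)$ for all $x\in X$. Then some element of $\Gamma(P,D)$ has the same property as $w$. If $D=1$, $X$ is a finite $p$-group and $w\in WP$, this element can be taken in the support of $w$.
\end{lem}

\pf Suppose first that $P$ is finite, and write $w=\sum_{C\in P/D}w_C$ with $w_C$ supported on $C$. The maps $y\mapsto\alpha(x)y\beta(x)^{-1}$ permute the components $w_C$ and preserve their augmentations. They act on $P/D$ through a $p$-group. As $\eps(w)$ is a unit, there is a fixed coset $C$ for which $\eps(w_C)$ is a unit, and $\eps(w_C)^{-1}w_C$ is as required. The same count, applied to the support of $w$, gives the last assertion.

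In general, for $U$ open and normal with $U\cap D=1$, let $X_U$ be the set of $g\in P$ such that $cg$ has the required property modulo $U$ for some $c\in V(WD)$. These sets are closed and non-empty, and decrease with $U$. Take $g$ in their intersection. Then $\alpha(x)g$ and $g\beta(x)$ have the same image in $P/D$. So for any $c$, the elements $\alpha(x)cg$ and $cg\beta(x)$ are supported on one coset of $D$. Such a coset maps injectively to $P/U$, hence the element $c$ found for any one $U$ works.\qed

For $D=1$ the following statement is Theorem \ref{weiss}(b). The point is that the group $K$ may now be infinite.

\begin{prop}\label{rigid}
Let $P$ be a finite $p$-group and $D$ a normal subgroup. Let $K$ be a subgroup of $V(\Z_pP)$ which normalizes the subring $\Z_pD$, and such that $K_0=K\cap\Z_pD$ has finite index in $K$. Then $v^{-1}Kv\subset\Gamma(P,D)$ for some unit $v$ of $WP$.
\end{prop}

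\pf The idea is to pass from $\Z_pP$ to a lattice on which $K_0$ acts trivially. Note that $\bar K=K/K_0$ is a $p$-group, since $V(\Z_pP)$ is a pro-$p$ group and $\Z_pD$ is closed.\vspace{2mm}

\noindent{\bf Step 1.}\quad The finite $p$-group $\Omega=P\times P\times\bar K$ acts on
\[ E=\Z_pP\ot_{\Z_pD}\Z_pP\qquad\mbox{by}\qquad(a,b,k)(x\ot y)=axk^{-1}\ot kyb^{-1}. \]
The normal subgroup $1\times D\times1$ acts freely, with coinvariants $\Z_p\bar P\ot_{\Z_p}\Z_p\bar P$, where $\bar P=P/D$. The image of $K$ in $V(\Z_p\bar P)$ is finite, so some unit $w$ satisfies $wKw^{-1}\subset\bar P$ there. Then $\Omega$ permutes the basis $\{xw\ot w^{-1}y\mid x,y\in\bar P\}$ of the coinvariants. By Theorem \ref{weiss}(a), $E$ has a basis which is permuted by $\Omega$.

As a $P\times P$-lattice, $E$ is the permutation lattice on the cosets of the diagonal copy $\Delta D$ of $D$. Permutation lattices of $p$-groups over $\Z_p$ determine the underlying sets. So $P\times P$ acts transitively on our basis, with stabilizers conjugate to $\Delta D$.

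Let $f$ be an element of this basis, and let $\mu\colon E\to\Z_pP$ be the multiplication map. As $\eps\mu$ is onto and is constant on the basis, $\eps\mu(f)$ is a unit. The stabilizer of $f$ fixes $\mu(f)$ under the action $(a,b,k)x=axb^{-1}$. Counting modulo $p$, it fixes some $g\in P$. After replacing $f$ by $(1,g,1)f$, all elements of its stabilizer are of the form $(a,a,k)$. Put
\[ \Pi=\{(k,a)\in K\times P\mid(a,a,k)f=f\}. \]
This group contains $K_0\times1$, projects onto $K$, and meets $1\times P$ in $1\times D$.\vspace{2mm}

\noindent{\bf Step 2.}\quad Let $K\times P$ act on $M=WP$ by $(k,a)m=kma^{-1}$. We show that $M$ is a direct summand of a module induced from $\Pi$.

Let $\tau_D\colon WP\to WD$ be truncation to $D$. The element $\tau_D(m)$ is characterized by $\tau(\tau_D(m)d)=\tau(md)$ for all $d\in WD$. As $\tau$ is a trace, $\tau_D$ commutes with conjugation by $K$. Write $f=\sum_ix_i\ot y_i$ and put $F(m)=\sum_i\tau_D(mx_i)y_i$; this depends only on $f$. For $(k,a)\in\Pi$ we have
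\[ F(m)=\sum_i\tau_D(max_ik^{-1})\,ky_ia^{-1}=k\,F(k^{-1}ma)\,a^{-1}, \]
so $F$ is $\Pi$-linear. Its transfer to $K\times P$ is $F^*(m)=\sum_gF(mg)g^{-1}$, where $g$ runs over a transversal of $D$ in $P$. Being $P$-linear, $F^*$ is left multiplication by $F^*(1)$, and
\[ \eps F^*(1)=\sum_i\sum_g\eps\tau_D(gx_i)\,\eps(y_i)=\sum_i\eps(x_i)\eps(y_i)=\eps\mu(f) \]
is a unit. So $F^*$ is an automorphism, and Higman's criterion shows that $M$ is a direct summand of the module induced from $M|_\Pi$.\vspace{2mm}

\noindent{\bf Step 3.}\quad The Krull--Schmidt theorem holds for $W$-lattices of finite rank over any group, and so does Green's indecomposability theorem \cite{Gr}. Indeed, induce an indecomposable lattice from a normal subgroup of index $p$. The endomorphism ring of the result is graded by $C_p$, with local identity component. Modulo an ideal contained in its radical, it is $\Fbar$ or a twisted group algebra of $C_p$ over $\Fbar$. Hence it is local. (This is the reason for working over $W$.)

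Since $\Pi$ contains $K_0\times1$, it is joined to $K\times P$ by a subnormal chain with factors of order $p$. As $M$ is indecomposable, Step 2 now shows that $M$ is itself induced from $\Pi$. That is, $M=\bigoplus_gM_1g$ for some $\Pi$-submodule $M_1$. As a right $WD$-module $M_1$ is projective, of rank $|D|$ over $W$. So $M_1=v\,WD$, and $v$ is a unit because it generates $M$ over $WP$. Given $k\in K$, choose $a$ with $(k,a)\in\Pi$. Then $kva^{-1}=vc$ with $c\in WD$, so $v^{-1}kv=ca$ and $\eps(c)=1$.\qed

We return to the group basis $H$.

\begin{cor}\label{prop}
Suppose that $D$ controls $K$ and that $\tD\le K$. If $D\le L$ and $K\subset\Z L$, there is a unit $v$ of $W[[\hat L]]$ which conjugates the image of $K$ into $\Gamma(\hat L,D_p)$.
\end{cor}

\pf Let $U_1\supset U_2\supset\cdots$ be a basis of open normal subgroups of $\hat L$ meeting $D_p$ trivially. Put $P_n=\hat L/U_n$ and $\Gamma=\Gamma(\hat L,D_p)$. By Theorem \ref{weiss}(b), the image of $\tD$ in $\Z_pP_n$ is conjugate to a subgroup of $P_n$. This subgroup is $D_p$, because $\Sigma\tD=\Sigma D$ is central. After this conjugation $K$ normalizes $D_p$, and the central elements provided by the control of $K$ are unchanged. So Proposition \ref{rigid} applies. It gives a homomorphism $\psi_n\colon K\to\Gamma/U_n$ which is conjugate in $WP_n$ to the natural map.

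By Lemma \ref{coleman}, the reduction of $\psi_{n+1}$ is conjugate to $\psi_n$ in $\Gamma/U_n$. Adjusting the $\psi_n$ successively, we may assume that they come from one homomorphism $\psi\colon K\to\Gamma$. The sets
\[ Y_n=\{y\in(W/p^n)P_n\mid\eps(y)=1,\ \ ky=y\psi(k)\mbox{ for all }k\in K\} \]
are non-empty, and are cosets of submodules in $W$-modules of finite length. They therefore satisfy the Mittag-Leffler condition, and any element $v$ of their inverse limit is as required.\qed

\section{Straightening maps}

The ring $W[[\hat L]]$ is the completion of $WL$ at the ideal generated by $p$ and $I(L)$. Hence inclusions $\Z K\subset\Z L$ and $\Z L\subset\Z K$ extend to the completions, and the ring
\[ \Lambda_p\;=\;\bigcup_LW[[\hat L]]\;=\;\bigcup_KW[[\hat K]] \]
is the same for both group bases. The maps from $G$ and $H$ to $\Lambda_p$ have kernels $T_{p'}$ and $\tT_{p'}$. In equations in $\Lambda_p$ we suppress these maps from the notation.

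We must now remove the factor $V(WD_p)$ from Corollary \ref{prop}. For a finite abelian $p$-group $C$, the first Fox quotient in characteristic $p$ only maps the units to $C/C^p$. The following lemma provides a natural map to $C$ itself. For each $p$ we fix a $\Z_p$-linear retraction $r\colon W\to\Z_p$.

\begin{lem}\label{rho}
Let $\Theta$ be a $p$-group of automorphisms of a finite $p$-group $X$, containing the inner ones, and let $C=X^\Theta$. There is a homomorphism $\rho\colon V(WX)^\Theta\to C$ which is the identity on $C$. It is compatible with isomorphisms of pairs $(X,\Theta)$ and with passage to $\Theta$-stable subgroups of $X$.
\end{lem}

\pf The group $C$ is abelian. Truncation to $C$ modulo $p$ is a ring homomorphism $(WX)^\Theta\to\Fbar C$, the Brauer homomorphism. So it suffices to construct a natural homomorphism $(\Fbar C)^\times\to C$ which is the identity on $C$.

Let $\partial\colon WC\to WC\ot_\Z C$ be the $W$-linear derivation with $\partial a=a\ot a$ for $a\in C$. Note that $(\tau\ot1)\partial=0$. The map
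\[ \theta\colon(WC)^\times\to W\ot_\Z C,\qquad\theta(u)=(\tau\ot1)(u^{-1}\partial u), \]
is a homomorphism, and $\theta(a)=1\ot a$. For $u=1+pw$ we have
\[ u^{-1}\partial u=\sum_{n\ge1}(-1)^{n-1}\frac{p^n}{n}\,\partial(w^n). \]
Here $p^n/n\in\Z_p$, and almost all terms vanish. So $\theta(u)=0$, and $\theta$ factors through $(\Fbar C)^\times$. Compose it with $r\ot1$. The compatibilities are clear from the formulas.\qed

Apply this to $X=D_p$, with $\Theta$ the group of automorphisms induced by $T$. Write $A_p(D)=V(WD_p)^T$ and let $B_p(D)$ be the kernel of $\rho$ on it. These are abelian subgroups of $\Lambda_p^\times$, which increase with $D$. They are normalized by $G$, and by $\hat L$ for $L\ge D$. Since $A_p(D)\cap\hat L=C_{D_p}(T)$, we have
\begin{equation}\label{semi}
A_p(D)\cdot\hat L\;=\;B_p(D)\rtimes\hat L .
\end{equation}

We come to the two main definitions. The group $K$ is \emph{$D$-saturated} if $\tD\le K$, and $T(K)$ induces on $\tD$ the same group of automorphisms as $\tT$. Since $\tT$ is locally finite, finite $D$-saturated subgroups exist for every $D$.

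A homomorphism $\phi\colon K\to G$ is a \emph{$D$-straightening} if
\begin{itemize}
\item[(S1)] $\pi\phi$ is conjugate in $Q$ to $\pi|_K$;
\item[(S2)] for every prime $p$ there is a unit $v$ of $\Lambda_p$ such that
\[ v^{-1}kv=z(k)\phi(k)\quad\mbox{with }z(k)\in B_p(D)\quad\mbox{for all }k\in K, \]
and $z(k)=1$ for $k\in T(K)$.
\end{itemize}
Such a map is injective: its kernel lies in $T(K)$ by (S1), and contains no element of order $p$ by (S2). Restrictions and $G$-conjugates of $D$-straightenings are $D$-straightenings. A $D$-straightening is a $D^*$-straightening for all $D^*\ge D$.

\begin{lem}\label{sat}
Suppose that $\tD\le K$ and that a unit $v$ of $\Lambda_p$ conjugates $T(K)$ into $T_p$. Then $v^{-1}\tD_pv=D_p$. If $K$ is $D$-saturated, then $v^{-1}T(K)v$ induces on $D_p$ the same group of automorphisms as $T$.
\end{lem}

\pf In $\Lambda_p$ the element $\Sigma\tD_p=\Sigma D_p$ is central, which gives the first assertion. If $K$ is $D$-saturated, conjugation by $v$ therefore embeds the group of automorphisms of $\tD_p$ induced by $\tT$ into the group of automorphisms of $D_p$ induced by $T$. It remains to see that these finite groups have the same order. A pair $(K,v)$ of this kind always exists: apply Corollary \ref{prop} to a finite $D$-saturated group, which is controlled by the trivial group. So the first order is at most the second, and the mirror image of this inequality gives equality.\qed

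\begin{prop}[Existence]\label{exist}
If $K$ is $D$-saturated and controlled by $D$, then $K$ has a $D$-straightening $\phi$ with $\pi\phi=\pi|_K$.
\end{prop}

\pf Choose $L$ with $D\le L$ and $K\subset\Z L$, and fix $p$. By Corollary \ref{prop} there is a unit $v$ of $W[[\hat L]]$ such that $\psi(k)=v^{-1}kv$ lies in $\Gamma=\Gamma(\hat L,D_p)$ for all $k\in K$. By the same corollary, $T(K)$ is conjugate into $\hat L$. So by Lemma \ref{coleman} we can multiply $v$ by an element of $\Gamma$ to achieve that $S=\psi(T(K))$ lies in $\hat L$, hence in $T(L)_p$.

Let $k\in K$ and write $\psi(k)=cg$ with $c\in V(WD_p)$ and $g\in\hat L$. The unit $c$ conjugates the map $s\mapsto gsg^{-1}$ on $S$ to the map $s\mapsto\psi(k)s\psi(k)^{-1}$, which is an automorphism of $S$. By the last part of Lemma \ref{coleman}, some $d\in D_p$ does the same. Then $cd^{-1}$ centralizes $S$, so it lies in $A_p(D)$ by Lemma \ref{sat}. Thus $\psi$ takes values in the group (\ref{semi}), and we can write
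\[ \psi(k)=z(k)\phi_p(k),\qquad z(k)\in B_p(D), \]
where $\phi_p\colon K\to\hat L$ is a homomorphism and $z$ is trivial on $T(K)$.

Project this equation to the completed group algebra of $\pi(L)$. It shows that $\pi\phi_p$ and $\pi|_K$ are conjugate by a unit, hence by an element of the completion of $\pi(L)$, according to Lemma \ref{coleman}. Multiplying $v$ by a suitable element of $\hat L$ we may assume that $\pi\phi_p=\pi|_K$. Then $\phi_p$ takes values in the preimage of $\pi(L)$ in $\hat L$, which is $L/T(L)_{p'}$. Now $L$ is the fibre product of the groups $L/T(L)_{p'}$ over $\pi(L)$. So the $\phi_p$ are induced by a single homomorphism $\phi\colon K\to L$, which is as required.\qed

\begin{prop}[Uniqueness]\label{unique}
If $K$ is $D$-saturated, any two $D$-straightenings $\phi,\phi'$ of $K$ are conjugate in $G$.
\end{prop}

\pf By (S1) we may assume that $\pi\phi=\pi\phi'$. Choose $L_0$ containing $D$, $\phi(K)$ and $\phi'(K)$. If $p$ does not divide $|T(L_0)|$, then $\phi$ and $\phi'$ agree in $\Lambda_p$. Choose $L\ge L_0$ so large that, for each of the finitely many other primes, the two units given by (S2) lie in $W[[\hat L]]$.

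Fix such a prime $p$. The homomorphisms $\psi=z\phi$ and $\psi'=z'\phi'$ from $K$ to $B_p(D)\rtimes\hat L$ are conjugate by a unit. By Lemma \ref{coleman} there are $c\in V(WD_p)$ and $g\in\hat L$ with $c^{-1}\psi c=g\psi'g^{-1}$. On $T(K)$ both $\psi$ and $g\psi'g^{-1}$ take values in $\hat L$, so there $c$ can be replaced by some $d\in D_p$. Passing from $(c,g)$ to $(cd^{-1},dg)$, we may assume that $c$ centralizes $\psi(T(K))$. By Lemma \ref{sat} this means that $c\in A_p(D)$. So $\psi$ and $\psi'$ are conjugate within the group (\ref{semi}). Projecting to $\hat L$ shows that $\phi$ and $\phi'$ are conjugate in $\hat L$.

This now holds for every prime, so $\phi$ and $\phi'$ are conjugate in every finite quotient of $L$. Let $k_1,\dots,k_n$ generate $K$. In $L^{n+1}$ put $x=(1,\phi k_1,\dots,\phi k_n)$, define $x'$ likewise, and let $\Delta$ be the diagonal subgroup. We have shown that $x'$ lies in the profinite closure of $\Delta x\Delta$. Double cosets in polycyclic groups are closed, by Lennox and Wilson \cite{LW}. Hence $x'\in\Delta x\Delta$, which says that $\phi$ and $\phi'$ are conjugate in $L$.\qed

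\begin{prop}[Symmetry]\label{sym}
Let $\phi$ be a $D$-straightening of a $D$-saturated group $K$. Then $D$ controls $K$. Moreover, in the mirror sense, $\phi(K)$ is $\tD$-saturated and $\phi^{-1}$ is a $\tD$-straightening.
\end{prop}

\pf Fix $p$, and let $v$ and $z$ be as in (S2). Let $L$ be so large that $K\subset\Z L$, $\phi(K)\le L$ and $v\in W[[\hat L]]$, and let $P$ be a finite $p$-quotient of $L$. By Lemma \ref{scalar}, $K$ has a subgroup of finite index whose elements $k$ are central in $\Z P$ and satisfy $\phi(k)=1$ in $P$. For these we have $k=v^{-1}kv=z(k)$ in $WP$, so $k$ maps into $\Z\bar D$. By Remark \ref{large}, $D$ controls $K$.

Lemma \ref{sat}, applied to all primes, shows that $\phi(\tD)=D$ and that $\phi(K)$ is saturated. It also shows that $x\mapsto vxv^{-1}$ is an isomorphism from $D_p$ to $\tD_p$ which carries the automorphisms induced by $T$ onto those induced by $\tT$. By Lemma \ref{rho} it carries $B_p(D)$ onto $B_p(\tD)$. Hence
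\[ v\,\phi(k)\,v^{-1}=\big(vz(k)^{-1}v^{-1}\big)\,k \]
is condition (S2) for $\phi^{-1}$. Condition (S1) is clear.\qed

\section{The isomorphism theorem}

Let $\mathcal F$ be the set of all isomorphisms $\phi\colon K\to\phi(K)$ such that, for some $D$, the group $K$ is $D$-saturated and $\phi$ is a $D$-straightening.

\begin{thm}\label{main}
Let $G$ be locally nilpotent and $\Z H=\Z G$ as above. The set $\mathcal F$ is non-empty. Given $\phi\in\mathcal F$, $h\in H$ and $g\in G$, some member of $\mathcal F$ extends $\phi$ and has $h$ in its domain and $g$ in its image. If $G$ is countable, there is an isomorphism $H\to G$ whose restriction to every finitely generated subgroup is a $D$-straightening for some $D$.
\end{thm}

The only point left is that $D$ has to grow with $K$. We deal with it by enlarging first the torsion subgroup of $K$, and only then the rest.

\begin{lem}\label{extend}
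Let $\phi$ be a $D$-straightening of a $D$-saturated group $K$. Let $D^*\ge D$ and $K^*\ge K$, where $K^*$ is $D^*$-saturated and controlled by $D^*$. Then $\phi$ extends to a $D^*$-straightening of $K^*$.
\end{lem}

\pf Put $K_1=K\,T(K^*)$. This group is both $D$-saturated and $D^*$-saturated. By Proposition \ref{sym}, $D$ controls $K$. As $K$ has finite index in $K_1$, it also controls $K_1$. So $K_1$ has a $D$-straightening $\phi_1$, by Proposition \ref{exist}. By Proposition \ref{unique} for the pair $(K,D)$, we may conjugate $\phi_1$ so that it extends $\phi$.

Now regard $\phi_1$ as a $D^*$-straightening. By Proposition \ref{exist}, $K^*$ has a $D^*$-straightening. By Proposition \ref{unique} for the pair $(K_1,D^*)$, a conjugate of it extends $\phi_1$.\qed

\noindent{\bf Proof of Theorem \ref{main}\,:}\quad The set $\mathcal F$ contains the isomorphism of trivial groups. Let $\phi\in\mathcal F$ belong to the pair $(K,D)$, and let $h\in H$. By Proposition \ref{control} some $D^*\ge D$ controls $\langle K,h\rangle$. Choose a finite $D^*$-saturated group $S$ and put $K^*=\langle K,h,S\rangle$. As $S$ is contained in the finite normal subgroup $T(K^*)$, the group $\langle K,h\rangle$ has finite index in $K^*$. So $D^*$ controls $K^*$, and by Lemma \ref{extend} the map $\phi$ extends to a member of $\mathcal F$ defined on $K^*$.

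By Proposition \ref{sym} and its mirror image, inversion is a bijection between $\mathcal F$ and its mirror image. So the same argument extends $\phi$ further until its image contains $g$.

If $G$ is countable then so is $H$. Enumerating both groups we obtain an increasing chain in $\mathcal F$ whose domains exhaust $H$ and whose images exhaust $G$. Its union is the required isomorphism.\qed

\begin{cor}
Let $G$ be a locally nilpotent group of any cardinality and $\Z H\cong\Z G$. Then $G$ and $H$ have the same finitely generated subgroups up to isomorphism. In particular they satisfy the same laws, and so have the same nilpotency class and derived length. They also satisfy the same sentences of $L_{\infty\omega}$.
\end{cor}

\pf The first assertions are immediate from Theorem \ref{main}. The last is Karp's characterization of partial isomorphism \cite{Ka}.\qed

\begin{cor}\label{uncount}
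Let $G$ be a locally nilpotent group of any cardinality. Suppose that $G$ is an FC-group or that $T(G)$ is finite. Then $\Z H\cong\Z G$ implies $H\cong G$.
\end{cor}

\pf Let $\Phi(K)$ be the set of restrictions to $K$ of those $\phi\in\mathcal F$ which are defined on $K$ and satisfy $\pi\phi=\pi$. It is non-empty by Propositions \ref{control} and \ref{exist}. If $T$ is finite, $\Phi(K)$ is clearly finite. In any case, two members of $\mathcal F$ extend by Lemma \ref{extend} to $D^*$-straightenings of a common $D^*$-saturated group, and these are conjugate. So $\Phi(K)$ is also finite if all conjugacy classes of $G$ are finite.

Hence the inverse limit of the sets $\Phi(K)$ is non-empty. An element of it is an injective homomorphism $\phi\colon H\to G$ with $\pi\phi=\pi$. By Lemma \ref{sat} its image contains every finite normal subgroup of $G$. Under either hypothesis these subgroups exhaust $T$, so $\phi$ is onto.\qed

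In general the conjugating elements in Lemma \ref{extend} range over an infinite set, and our argument does not pass through limit ordinals. We therefore leave the following question open.

\begin{pbm}\label{open}
Is every uncountable nilpotent group determined by its integral group ring?
\end{pbm}

\end{document}
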